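# Explicit Large Sets of Steiner Systems via Local Graph Coloring

Claude

*Autonomous unpublished manuscript*

**Abstract.** A large set of Steiner systems is a partition of all $k$-subsets of an $n$-set into systems $S(t,k,n)$. Keevash showed by probabilistic methods that large sets exist for all large $n$ satisfying the divisibility conditions. We construct them explicitly for all fixed $t<k$ and all sufficiently large such $n$. A deterministic algorithm finds the class of a given $k$-set, or the block of a given class through a given $t$-set, in time $2^{O(\log^* n)}\log n$. The same construction gives i) resolvable Steiner systems; ii) complete resolutions, including large sets of Kirkman triple systems; and iii) constant-weight codes that meet the Johnson bound exactly, with polylogarithmic encoding and decoding. The proof uses no probability and does not assume the existence of designs.

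## I. Introduction

A Steiner system $S(t,k,n)$ is a family of $k$-subsets of $[n]$, called blocks, that covers every $t$-set exactly once. It can exist only if $n$ is *$t$-admissible*, meaning that $\binom{k-h}{t-h}$ divides $\binom{n-h}{t-h}$ for $0\le h\le t$. A *large set* partitions all $k$-subsets into $\binom{n-t}{k-t}$ such systems. Questions about these partitions go back to Kirkman and Sylvester, and their existence for large $n$ was settled by Keevash [13].

That proof is probabilistic, and it left open the problem of constructing large sets explicitly. Even for $(t,k)=(3,4)$ this problem has a long history [7]. We solve it for all $t$ and $k$ and all sufficiently large admissible $n$. The construction is strongly explicit: any one block can be computed in time nearly linear in the length of its description.

### A. Our Approach

We view a large set as an exact decomposition of a hypergraph, and split the vertices into groups of constant size indexed by $\mathbb Z_N$. Reed–Solomon codewords over $\mathbb Z_N$ give a design on the groups that covers everything a constant number $\lambda$ of times. Checksums inside the groups then reduce $\lambda$ to one.

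A separate checksum coordinate for every set of groups would make the group size grow with $N$. However, two sets need different coordinates only if they lie in a common codeword. This conflict graph has bounded degree, so a proper coloring assigns the coordinates, and a single color can be computed locally.

Edges that meet a group more than once are treated first, in order of the number of groups they meet. Each stage leaves pieces of bounded size, and each piece satisfies the divisibility conditions by itself. Every piece is absorbed using a few private groups, which are found by further local colorings.

### B. Our Results

*Nested Steiner systems.* Fix $0\le t_1<\dots<t_\ell\le k$ with $t_1<k$ and $t_\ell\ge1$, and put
$$c_i=\binom{n-t_i}{t_{i+1}-t_i}\Big/\binom{k-t_i}{t_{i+1}-t_i}.$$
A *$(t_1,\dots,t_\ell)$-nested system* is an $S(t_\ell,k,n)$ whose blocks carry labels $(z_1,\dots,z_{\ell-1})$, where $z_i$ takes $c_i$ values. For every $i$, the blocks with any given values of $z_i,\dots,z_{\ell-1}$ must form an $S(t_i,k,n)$.

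**Theorem 1.** *For every sufficiently large $n$ that is $t_i$-admissible for all $i$, there is a $(t_1,\dots,t_\ell)$-nested system with the following property. Given $n$, $i$, a $t_i$-set $T$, and $z_i,\dots,z_{\ell-1}$, a deterministic algorithm outputs the block with these labels that contains $T$, together with its full label, in time $2^{O(\log^*n)}\log n$.*

Labels are written in the mixed-radix form of Section V. The chain $(1,t)$ gives resolvable Steiner systems, and $(1,2,\dots,k)$ gives complete resolutions. For $k=3$ the latter are the large sets of Kirkman triple systems in Sylvester's problem. Two other chains give the following.

**Corollary 2.** *Fix $1\le t<k$. For all large $t$-admissible $n$, there is a large set of $S(t,k,n)$ in which the class of a $k$-set can be computed in time $2^{O(\log^*n)}\log n$. A $k$-set can be recovered from its class and any $t$ of its points in the same time.*

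**Corollary 3.** *Fix $1\le t<k$. For all large $t$-admissible $n$, there is a binary code of length $n$, weight $k$ and distance $2(k-t+1)$ with exactly $\binom nt/\binom kt$ codewords. With words given by their supports, it has a bijective encoder and a decoder for $k-t$ errors that run in time $\operatorname{polylog}(n)$.*

*General decompositions.* We derive Theorem 1 from a more general statement. Let every vertex have one of finitely many *sorts*. The *type* of a set is the vector counting its vertices of each sort. Fix a type $\mathbf f$ of size $f$, and a nonempty set $E$ of types $\mathbf p\le\mathbf f$, all of the same size $\kappa$, where $1\le\kappa<f$.

An *edge* is a set whose type is in $E$, and a *tile* is a set of type $\mathbf f$. Let $H(V)$ be the set of edges inside $V$. We identify sets of edges with their formal sums, put $\partial Q=H(Q)$ for a tile $Q$, and extend $\partial$ linearly. A set of edges is *divisible* if it equals $\partial\Phi$ for an integer combination $\Phi$ of tiles, which may use extra vertices. A *packing* is a set of edge-disjoint tiles, and it is a *decomposition* of the edges it covers.

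**Theorem 4.** *Let $\mathbf v\ge0$ and $\mathbf a>0$ be integer vectors such that*

1. *the number $\mu=(f-\kappa)!\prod_i a_i^{f_i-p_i}/(f_i-p_i)!$ is the same for all $\mathbf p\in E$;*
2. *$H(V)$ is divisible whenever $V$ has type $\mathbf v+x\mathbf a$ with $x\ge0$ an integer.*

*Then for all large $M$ and $V$ of type $\mathbf v+M\mathbf a$, there is a decomposition of $H(V)$ in which the tile containing a given edge can be computed deterministically in time $2^{O(\log^*M)}\log M$.*

### C. Related Work

*Existence theorems.* Steiner systems exist for all large admissible $n$ by Keevash [12], with further proofs in [8], [5] and [14]. Keevash [13] extended this to resolvable systems, large sets and complete resolutions. Lovett, Rao and Vardy [17] obtained large sets of designs of large index. All these proofs are probabilistic. Our contribution is the explicit construction.

*Constructions.* Large sets are classical for $t=1$ [1] and for triple systems [18], [21]. Teirlinck [20] constructed large sets of $t$-designs with $k=t+1$ and large index. The closest recent result is due to Cui et al. [3]. For $t\ge4$, they deterministically construct systems $S(t,t+1,n)$ for admissible $n$ within a bounded distance below large powers of $27$, and list the blocks in time polynomial in $n$. Theorem 1 covers all block sizes and all large admissible orders, gives entire large sets, and computes each block without listing the others.

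*Techniques.* Reducing the index by checksums is Wilson's block spreading, which Blanchard [2] extended to higher strength. Lemma 8 is a variant of it. Lemma 11 follows the splitting and elimination scheme for absorbers in [14] and [4], with a different gadget. We use distributed coloring [16], [9], evaluated at a single vertex as in Parnas and Ron [19] and Li, Gabrys and Farnoud [15, Theorem 1].

### D. Basic Definitions and Notations

Until Section V, we assume the hypotheses of Theorem 4 and write $\delta=f-\kappa$.

Let $I$ be a subset of an edge. The *$I$-edges* and *$I$-tiles* are obtained by deleting $I$ from the edges and tiles containing it. Their sizes are $r=\kappa-|I|$ and $q=r+\delta$. If $L$ is divisible, then its *link* $L(I)=\{e\setminus I: I\subseteq e\in L\}$ is divisible with respect to $I$-tiles, as one sees by keeping only the tiles that contain $I$.

We split vertex sets into a *stem* $S$, of type $\mathbf v+x\mathbf a$, and *groups*, all of the same type $m\mathbf a$. For a set $X$:

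- its *support* is the set of groups it meets, and its *level* is their number;
- its *core* consists of its vertices that lie in the stem or share a group with another vertex of $X$;
- it is *transversal* if its core is empty.

Let $H_U$ be the set of edges with support $U$, and put $H_{\mathcal G}=\bigcup_{U\in\mathcal G}H_U$.

**Fact 5.** *Every $H_U$ is divisible.*

Indeed, by inclusion–exclusion, $H_U$ is a signed sum of sets $H(V')$, where $V'$ consists of the stem and some groups.

**Fact 6.** *Let $I$ equal its own core and have level $s$. Let $B$ be a transversal set that avoids the groups met by $I$. If $X\subseteq I\cup B$ and $|X|\ge|I|+r$, then either $X=I\cup T$ with $T\subseteq B$ and $|T|=r$, or $|X\cap B|>r$ and $X$ has level greater than $s+r$.*

This is clear if $I\subseteq X$. If $X$ omits $a\ge1$ vertices of $I$, it has at least $r+a$ vertices in $B$ and loses at most $a/2$ groups of $I$.

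We also use two classical results of linear algebra.

**Fact 7.** *(a) [10] If $r\le q\le v-r$, the inclusion matrix of $r$-subsets against $q$-subsets of $[v]$ has full row rank over $\mathbb Q$.*

*(b) [11], [22] If $n\ge k+t$ is $t$-admissible, there is an integral $S(t,k,n)$, that is, an integer combination of $k$-sets covering every $t$-set with total weight one.*

## II. Decompositions on a Bounded Number of Groups

In this section, we first build codes with prescribed checksums. We then use them to cover all edges with given supports. Finally, we show that every divisible set of edges can be completed to a decomposable one.

Throughout, $\Omega$ is a product of finite fields, each with more than $f2^f$ elements, and $\lambda=|\Omega|$ is a multiple of $\mu$.

### A. Codes with Prescribed Checksums

A *word* on a set $b$ assigns a vector $z_x\in\Omega^d$ to each $x\in b$. A *check* on $Z\subseteq b$ is an equation $\sum_{x\in Z}z_x(c)=y$, with coordinate $c\in[d]$ and value $y\in\Omega$.

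**Lemma 8.** *Let $r<|b|\le f$. Consider checks with distinct coordinates on sets of size at least $r$. Suppose each $r$-set carries at most one check and some $r$-set carries one. If $r=0$, suppose the check on $\emptyset$ has value $0$. Then there is a set of words satisfying all the checks such that*

1. *distinct words agree in fewer than $r$ positions;*
2. *if an $r$-set $T$ carries a check, every assignment on $T$ satisfying it extends to one of the words.*

*Proof.* If $r=0$, take any one word satisfying the checks. Let $r\ge1$.

Fix a coordinate $c$ whose check is on $Z$, and a field $\mathbb F$ of $\Omega$. We want vectors $v_x\in\mathbb F^r$, $x\in b$, with $\sum_{x\in Z}v_x=0$, such that every $r$-set $T\ne Z$ gives a basis. Since $Z\not\subseteq T$, the equation leaves the vectors on $T$ free. So the determinant for $T$ is a nonzero polynomial on the solution space. The product of these determinants has degree less than $|\mathbb F|$, and hence is nonzero at some point.

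Take the code $\{(\langle u,v_x\rangle)_x:u\in\mathbb F^r\}$, form the product over the fields of $\Omega$, and translate it to satisfy the check. In the resulting code $\mathcal C_c\subseteq\Omega^b$, every $r$-set other than $Z$ is an information set. For a coordinate without a check, do the same without the equation.

For each $r$-set $T$ with a check, let $c_T$ be its coordinate and fix $x_T\in b\setminus T$. Take the words whose $c$-th coordinate lies in $\mathcal C_c$ for all $c$, and for which
$$\sum_T z_{x_T}(c_T)=0.\tag{1}$$
The values on an $r$-set without a check determine the word. Now let $T$ have a check, and fix values on $T$ satisfying it. They determine every coordinate except $c_T$. Replacing one element of $T$ by $x_T$ gives an information set of $\mathcal C_{c_T}$, so there is one completion for each value of $z_{x_T}(c_T)$. Exactly one of these satisfies (1). ∎

### B. Covering All Edges with Given Supports

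**Lemma 9.** *There is $d_0$ such that the following holds for groups of type $\lambda^d\mathbf a$ with $d\ge d_0$. For any subset $I$ of an edge, the transversal $I$-edges in any $q$ groups disjoint from $I$ can be decomposed into transversal $I$-tiles, any two of which share at most $r$ vertices.*

*Proof.* Write each group as a base set of type $\mathbf a$ times $\Omega^d$. In the $q$ base sets, each transversal $I$-edge extends to exactly $\mu$ transversal $I$-tiles: we choose the sorts in the remaining $\delta$ base sets, and then the vertices.

Take $\lambda/\mu$ copies of every such tile. For each base $I$-edge, label the $\lambda$ copies containing it bijectively by $\Omega$. For each base $(r+1)$-set, label the copies containing it injectively by vectors over $\Omega$. Give each of these sets its own coordinates, which is possible for large $d$. If $r=0$, keep only the copy whose label on $\emptyset$ is $0$.

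Apply Lemma 8 to each copy, with its labels as check values. Each word $z$ on a copy $b$ gives the $I$-tile $\{(x,z_x):x\in b\}$. The checksum of a transversal $I$-edge selects one copy, and exactly one word of that copy covers it. Tiles from the same copy share fewer than $r$ vertices. Tiles from different copies cannot share $r+1$ vertices, since their checksums there differ. ∎

From now on, all groups have type $\lambda^d\mathbf a$ with $d\ge d_0$.

**Lemma 10.** *Let the groups have size $g$, let $P\ge2^{|S|+fg}$, and let $0\le j\le\kappa$. Suppose some groups are divided into $j+\delta$ classes. Let $\mathcal G$ be a family of $j$-sets of groups. Let $\mathcal B_1,\dots,\mathcal B_P$ be families of blocks, each block having one group from every class. Assume that*

1. *each member of $\mathcal G$ lies in exactly one block of each $\mathcal B_\pi$;*
2. *every other set of at least $j$ groups lies in $B\in\mathcal B_\pi$ for at most one pair $(\pi,B)$.*

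*Then there is a packing that covers $H_{\mathcal G}$ and in which the support of every tile is a block.*

*Proof.* Identify all groups with one standard group. The core of an edge of $H_{\mathcal G}$ then has a *pattern*, which is a subset of $S\cup([j+\delta]\times[g])$. Assign distinct indices $\pi\le P$ to the patterns that occur.

For each such $\pi$ and each $B\in\mathcal B_\pi$, let $I$ be the copy of the pattern in the stem and the groups of $B$. It meets $j-r$ groups, where $r=\kappa-|I|$. Apply Lemma 9 to the other $q$ groups of $B$, and add $I$ to each $I$-tile. The resulting tiles cover $H_{\mathcal G}$.

Let $e$ be an edge of one of these tiles $I\cup A$. By Fact 6, either $e$ has level $j$ and core $I$, or it has larger level and $|e\cap A|>r$. If its support is in $\mathcal G$, then its core determines $\pi$, and condition 1 determines $B$. Otherwise condition 2 determines both. In either case, Lemma 9 then determines $A$. ∎

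### C. Completing a Divisible Set

In this subsection we may add *new* groups. The groups already present are *old*.

**Lemma 11.** *Let $L$ be a nonempty divisible set of transversal $I$-edges. There are sets $\mathcal A^+,\mathcal A^-$ of transversal $I$-tiles, lying in new groups and groups met by $L$, such that $\partial\mathcal A^+=L+\partial\mathcal A^-$ and*

1. *every tile meets at most $r$ old groups, and any two tiles meet at most $r$ common groups;*
2. *within $\mathcal A^-$, both bounds improve to $r-1$.*

*Proof.* In this proof, edges and tiles mean $I$-edges and $I$-tiles. Every vertex that we create is placed in its own new group. If $r=0$, let $\mathcal A^+$ be one new tile and let $\mathcal A^-$ be empty. Assume $r\ge1$.

*A transversal integral solution.* Write $L=\partial\Phi_0$, and let $W$ be the set of vertices used. For $v\in W$, let $\tau_v$ be the linear operator that replaces $v$ by a new vertex $v'$ of the same sort. These operators commute with each other and with $\partial$. The operators
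$$\Pi_X=\prod_{v\in X}(1-\tau_v)\prod_{v\in W\setminus X}\tau_v,\qquad X\subseteq W,$$
sum to the identity, and $\Pi_X$ annihilates every subset of $W$ not containing $X$. Hence $L=\partial\Phi$, where $\Phi$ is the sum of $\Pi_X\Phi_0$ over the sets $X$ contained in edges of $L$. The old vertices of each tile of $\Phi$ lie in an edge of $L$, so these tiles are transversal. Call their vertices and groups *initial*.

*A gadget.* Given a tile $Q$ and a set $X$ of its edges, define
$$Q_X=\{(v,\{e\in X:v\notin e\}):v\in Q\},$$
where $(v,\cdot)$ has the sort of $v$. The tiles $Q_X$ and $Q_Y$ have the same copy of $v$ exactly when $v$ lies in every edge of $X\triangle Y$. Thus distinct tiles intersect in an edge if $|X\triangle Y|=1$, and in fewer than $r$ vertices otherwise. Consequently,
$$\partial\sum_X(-1)^{|X|}Q_X=0.\tag{2}$$
Also, for any edge $e$, the set $Q_X\cap(Q_\emptyset\cup Q_{\{e\}})$ lies in $Q_\emptyset$ if $e\notin X$, and in $Q_{\{e\}}$ if $e\in X$.

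*Splitting.* Treat $\Phi$ as a multiset of signed tiles. Identify each with $Q_\emptyset$ in its own gadget, whose other vertices are new, and use (2) to replace it by the other tiles of that gadget. The boundary is still $L$, and we now have:

- (a) Each tile is transversal and has at most $r$ initial vertices. If it has $r$, they form an edge.
- (b) Any two tiles meet at most $r$ common groups. If they have the same sign and meet $r$ common groups, these groups are initial.

*Elimination.* Suppose a negative tile $Q^-$ contains an edge $e$ of initial vertices. As $L$ has no negative coefficients, some positive tile $Q^+$ contains $e$. By (b), they have no other group in common. Take a gadget with $Q_\emptyset=Q^+$, $Q_{\{e\}}=Q^-$ and all other vertices new. Use (2) to replace $Q^+-Q^-$ by the other tiles of the gadget.

Each inserted tile meets the previous vertices inside just one of $Q^+,Q^-$. It does so either in fewer than $r$ vertices, or in an edge other than $e$, in which case it has the sign of that tile. The only initial vertices of $Q^\pm$ are those of $e$. So every inserted tile has fewer than $r$ initial vertices, and (a) and (b) persist.

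Each elimination reduces the number of negative tiles with $r$ initial vertices. When none remain, (a) and (b) give the lemma. ∎

**Lemma 12.** *Let $L$ be a finite divisible set of edges, all of level at least $j$. There is a finite family $\mathcal G$ of sets of groups, each of size between $j$ and $\kappa$ and each containing a new group, such that $L\cup H_{\mathcal G}$ has a decomposition.*

*Proof.* We use downward induction on $j$. If $j>\kappa$, then $L$ is empty.

Let $I$ be the core of an edge of $L$ of level $j$. It meets $j-r$ groups, where $r=\kappa-|I|$. Every edge of $L$ containing $I$ has level at least $j$, and therefore has core $I$. So $L(I)$ is transversal and avoids the groups of $I$. Apply Lemma 11 to obtain $\mathcal A_I^\pm$, using separate new groups for each $I$.

For each $I$ and each $A\in\mathcal A_I^-$, we build a packing that contains $I\cup A$. Take $P$ as in Lemma 10, a prime $p>\max(P,f)$, and groups indexed by $[j+\delta]\times\mathbb F_p$, with classes given by the first index. Let $\mathcal G_A$ consist of all $j$-sets of groups from distinct classes. Let $\mathcal B_\pi$ consist of the graphs of the polynomials of degree at most $j$ whose coefficient of $x^j$ is $\pi$. By interpolation, Lemma 10 applies and gives a packing covering $H_{\mathcal G_A}$.

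Choose an $I$-edge $T\subseteq A$, and identify a member of $\mathcal G_A$ with the support of $I\cup T$. The tile covering $I\cup T$ has its other $\delta$ vertices in $\delta$ further groups. Identify these with the groups of $A\setminus T$ so that the tile becomes $I\cup A$. Let all remaining groups be new. Now take all these packings, remove the tiles $I\cup A$, and add the tiles $I\cup B$ for $B\in\mathcal A_I^+$.

We claim that the result is a packing. Call the set of groups used for one $A$, or the support of one $I\cup B$, a *region*. By Lemma 11, each region has at most $j$ old groups, and two regions share at most $j$ groups. For the regions of the tiles $A$, both bounds are $j-1$.

It follows that the families $\mathcal G_A$ are disjoint and that their members contain new groups. Let $\mathcal G_0$ be their union. All covered edges have level at least $j$. By Fact 6 and the identity $\partial\mathcal A_I^+=L(I)+\partial\mathcal A_I^-$, those of level $j$ are exactly the level-$j$ edges of $L\cup H_{\mathcal G_0}$, each covered once. A covered edge of larger level lies in only one region, so it too is covered once, and it meets a new group. This proves the claim.

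Let $\mathcal G_1$ be the family of supports of these edges of larger level. The uncovered part of $L\cup H_{\mathcal G_0\cup\mathcal G_1}$ is divisible by Fact 5, and its edges have level at least $j+1$. Apply the induction hypothesis to it, regarding all present groups as old. ∎

## III. Locally Computable Families of Frames

In this section, we show how to place many configurations of bounded size in $\mathbb Z_N$ without conflicts. Quantities written $O(1)$ are bounded independently of $N$, and $N$ is large. A computation is *fast* if it takes time $2^{O(\log^*N)}\log N$. Elements of $\mathbb Z_N$ are represented by $0,\dots,N-1$.

### A. Coloring a Single Vertex

**Lemma 13.** *Suppose a graph has vertex names of $O(\log N)$ bits, degree at most $\Delta=O(1)$, and fast adjacency lists. Then it has a proper $(\Delta+1)$-coloring whose value at any given vertex is fast to compute.*

*Proof.* A deterministic distributed algorithm finds such a coloring in $R=O(\log^*N)$ rounds, with $O(\log N)$ bit operations per vertex and round [9], [16]. The color of a vertex depends only on its ball of radius $R$, which has $2^{O(\log^*N)}$ vertices. We simulate the algorithm on this ball, as in [19], [15]. ∎

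### B. Frames and Private Points

**Definition 14.** A *family of dimension $j$* is a collection of tuples $(x_1,\dots,x_h)$ of distinct elements of $\mathbb Z_N$, called *frames*, with $j\le h=O(1)$. Frames are indexed by some of the pairs $(\theta,g)$, where $\theta$ takes $O(1)$ values and $g$ is a polynomial over $\mathbb Z_N$ of degree less than $j$. They satisfy
$$x_i=g(i)+O(1).$$
The family is *fast* if it is fast to decide whether an index is present and to compute its frame.

Frames have two properties.

- **(F1)** Any $j$ points lie in $O(1)$ frames, and for a fast family these are fast to list. Indeed, there are $O(1)$ choices for the positions and offsets of the points. Each choice determines $\eta g$, where $\eta=O(1)$ is a nonzero Vandermonde determinant, and so leaves $O(1)$ choices for $g$.
- **(F2)** Any $j+1$ points of a frame satisfy a relation $\sum h_ix_i=O(1)$ in $\mathbb Z_N$, in which all the $h_i$ are nonzero bounded integers. This is the $j$-th divided difference of $g$, with denominators cleared.

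**Lemma 15.** *Let $\mathcal F$ be a fast family of dimension $j$. Let $\mathcal E$ be a union of $O(1)$ fast families of dimension at most $j$, and let $\rho=O(1)$. We can append $\rho$ points to each frame of $\mathcal F$, keeping a fast family of dimension $j$, so that the following holds. If a set of more than $j$ points of an extended frame includes one of its appended points, then it lies in no other extended frame and in no frame of $\mathcal E$.*

*Proof.* First let $\rho=1$, and let the frames have length $h$. For $F\in\mathcal F$, forbid all points of all frames of $\mathcal F\cup\mathcal E$ that share at least $j$ points with $F$. By (F1), this forbids $O(1)$ points. By Lemma 13, we can color $\mathcal F$ so that frames sharing at least $j$ points have different colors.

We also need a relation with Schütte's domination property [6]. A *seal* is a pair $(i,A)$, where $A\subseteq[h^2+h+1]$, $|A|\le h$ and $i\in[h^2+h+1]\setminus A$. It *dominates* $(i',A')$ if $i'\in A$ and $i\notin A'$. Two seals never dominate each other. Any $h$ seals are dominated by a common seal: let $A$ be the set of their first entries, and choose $i$ outside $A$ and outside their second entries.

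Give each point of $\mathbb Z_N$ a seal and a color, cycling periodically through all possible pairs. To the frame $F$ with polynomial $g$, append the first point $y_F$ from $g(h+1)$ onward that is not forbidden, has the color of $F$, and has a seal dominating the seals of all points of $F$. Then $y_F=g(h+1)+O(1)$.

Let $y_F\in Z\subseteq F\cup\{y_F\}$ with $|Z|>j$. Since $y_F$ is not forbidden, $Z$ lies in no frame of $\mathcal F\cup\mathcal E$. So if $Z\subseteq F'\cup\{y_{F'}\}$ for another frame $F'$, then $y_{F'}\in Z$. If $y_F\ne y_{F'}$, then $y_F\in F'$ and $y_{F'}\in F$, so their seals dominate each other. If $y_F=y_{F'}$, then $F$ and $F'$ have the same color and share $j$ points. Both cases are impossible.

For general $\rho$, repeat this step. If a set violated the conclusion, consider the last appended position that it occupies in the extended frames concerned. It would already violate the conclusion at the step that filled this position. ∎

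### C. Avoiding Earlier Frames

Fix constants $K\ge j$ and $\Theta$, and assume that $N$ is coprime to $K!$. For an integer $\Lambda$, an index $\theta\in[\Theta]$, and a polynomial $g$ of degree less than $j$, define the *cell*
$$(x_1,\dots,x_K),\qquad x_i=g(i)+\Lambda^{\theta K+i}.$$

**Lemma 16.** *Let $\mathcal E$ be a union of $O(1)$ families. Suppose some subsets of $\mathbb Z_N$ are marked, and each marked set lies in a frame of $\mathcal E$ whose dimension is smaller than the size of the set. Then there is a constant $\Lambda$ with the following property.*

*Place any unmarked $j$-set in any $j$ positions. For each $\theta$, exactly one cell extends this placement. For all but at most $j$ values of $\theta$, this cell has distinct entries and no marked subset of size at least $j$.*

*Proof.* Let $A$ be the set of positions, and let $u\in\mathbb Z_N^j$ be the values placed there. The Vandermonde determinant $\eta$ of $A$ is a unit modulo $N$, which gives the first assertion. In the rest of the proof, all bounds are independent of $\Lambda$.

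Suppose the cell for $\theta$ fails. Then it satisfies a relation $\sum h_ix_i=O(1)$ with bounded integer coefficients and with $h_b\ne0$ for some $b\notin A$. For two equal entries this is clear. A marked subset of size at least $j$ must use a position $b\notin A$, and (F2) supplies a relation involving $b$.

Multiply the relation by $\eta$ and interpolate $g$ from $A$. We obtain
$$\langle\gamma_\theta,u\rangle+\sum_i\alpha_{\theta,i}\Lambda^{\theta K+i}=O(1)\quad\text{in }\mathbb Z_N,$$
where $\gamma_\theta\in\mathbb Z^j$ and the integers $\alpha_{\theta,i}$ are bounded, and $\alpha_{\theta,b}=\eta h_b\ne0$.

If $j+1$ values of $\theta$ fail, their vectors $\gamma_\theta$ satisfy a nontrivial dependence with bounded integer coefficients. Combining the equations eliminates $u$. The exponents $\theta K+i$ are distinct and positive, so a nonzero integer polynomial with bounded coefficients vanishes at $\Lambda$ modulo $N$. If $\Lambda$ is a large enough constant, its value is a nonzero integer. For large $N$ this integer is smaller than $N$ in absolute value, a contradiction. ∎

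## IV. Construction of the Decomposition

In this section, we fix the parameters, describe one stage of the construction, and prove Theorem 4. Whenever a choice is arbitrary, we take the lexicographically first option.

### A. Parameters

Put $K=3f$. For $s+r\le\kappa$, let $\nu_0=(K-s)!/(K-s-r)!$. Consider integer-valued functions $\nu$ on the $r$-subsets of a $(K-s)$-set such that
$$(\Theta-\kappa)\nu_0\le\nu(T)\le\Theta\nu_0.\tag{3}$$
Equal positive weights on the $(r+\delta)$-subsets cover all $r$-subsets equally. By Fact 7(a), every function close enough to a positive constant therefore comes from nonnegative weights. Fix $\Theta>\kappa$ so large that, for every $\nu$ satisfying (3), there are nonnegative rational weights covering each $T$ with total weight $1/\nu(T)$.

There are finitely many triples $(s,r,\nu)$, and we fix one solution for each. Let $\lambda_0$ be a common multiple of $2\mu$ and all the denominators, and put $\lambda=\lambda_0^{2f}$. Every prime power in the factorization of $\lambda$ exceeds $f2^f$, so there is a ring $\Omega$ of order $\lambda$ as in Section II. Next, set
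$$m=\lambda^{d_0},\qquad P=2^{|\mathbf v|+(f+1)m|\mathbf a|},\qquad\Gamma=\Theta K^\kappa,$$
where $|\cdot|$ is the sum of the entries. Choose $D$ with $\lambda^D>4^\kappa\,\Gamma2^K\lambda P$, and put $d=\Gamma2^KD$.

We partition $V$ at two scales. A *small group* has type $m\mathbf a$. A *large group* consists of $\lambda^d$ small groups, indexed by $\Omega^d$. Let $N$ be the largest integer with $N\equiv1\pmod{K!}$ and $Nm\lambda^d\le M$. Split $V$ into $N$ large groups, indexed by $\mathbb Z_N$, and a large stem of size $O(1)$. Split the large stem further into small groups and a small stem of type $\mathbf v+x\mathbf a$ with $x<m$. Section II applies at both scales.

A *cluster* is a set of at most $\kappa$ small groups. For a cluster $W$, let $h_W$ be the set of edges with support $W$ at the small scale. For $U\subseteq\mathbb Z_N$, the notation $H_U$ refers to the large scale.

The small groups are themselves divided among the large groups and the large stem. So a set of small groups has a support in $\mathbb Z_N$, a level and a core. Suppose the core of a cluster has support $\sigma=(\sigma_1<\dots<\sigma_s)$. The *shape* of the cluster records:

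- its elements in the large stem;
- the subsets of $\Omega^d$ that it occupies in $\sigma_1,\dots,\sigma_s$;
- the number $r$ of its elements outside the core.

There are $O(1)$ shapes, and a shape determines the level $j=s+r$.

### B. One Stage

We run one stage for each shape, in nondecreasing order of level. A stage of level $j$ creates a fast family of dimension $j$ and marks some subsets of its frames, all of size greater than $j$. We maintain the following invariant.

> The tiles chosen so far form a packing. It covers exactly the sets $H_U$ with $U$ marked and the sets $h_W$ for which the shape of $W$ has been treated.

Fix the current shape, with parameters $s,r,j$. Write $J_\sigma$ for its core when placed at $\sigma$, and put $j'=|J_\sigma|+r$. A cluster is *main* if it has this shape and its support is unmarked. It has the form
$$J_\sigma\cup\{(x,z_x):x\in T\},\qquad |T|=r.\tag{4}$$

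**Step 1: Base blocks.** Take the cells of Lemma 16, with $\mathcal E$ the frames of earlier stages. The first $s$ entries of a cell are its *head*, and the others are its *tail*. A cell is *valid* if its entries are distinct, its head is increasing, and it has no marked subset of size at least $j$. The valid cells form a family of dimension $j$, and any $j$ points lie in at most $\Gamma$ of them.

For an unmarked $j$-set $\sigma\cup T$, let $\nu(\sigma,T)$ count the valid cells with head $\sigma$ whose tail contains $T$. There are $\nu_0$ placements of $T$, so Lemma 16 shows that this number satisfies (3).

On the tail of each valid cell, take the weights fixed for $\nu(\sigma,\cdot)$ and multiply them by $\lambda$. This gives a multiset of *base blocks* $\beta=(\sigma,b)$ with $|b|=r+\delta$. Each belongs to one cell, and each cell has at most $2^K\lambda$ of them.

Every unmarked pair $(\sigma,T)$ lies in exactly $\lambda$ base blocks with head $\sigma$. Label these bijectively by values $y(\beta,T)\in\Omega$. If $r=0$, keep only the base blocks with label $0$.

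**Step 2: Lifting.** Consider the subsets of valid cells that have size at least $j$, and join two of them if they lie in a common valid cell. This graph has degree less than $\Gamma2^K$. Color it by Lemma 13, and give each color $D$ of the $d$ coordinates. Thus each such set $Z$ has $D$ coordinates, and different subsets of one valid cell have disjoint coordinates.

For each base block $\beta=(\sigma,b)$ and each $\pi\in[P]$, we impose two kinds of checks on words on $b$.

- For each $r$-set $T\subseteq b$, the sum over $T$ in the first coordinate of $\sigma\cup T$ equals $y(\beta,T)$.
- For each $Z\subseteq\sigma\cup b$ with $|Z|>j$, the sum over $Z\cap b$ in the coordinates of $Z$ equals a vector $y(\beta,\pi,Z)\in\Omega^D$.

The latter vectors are chosen as follows. The *$Z$-checksum* of a set of small groups is the sum of their indices in the coordinates of $Z$, where small groups in the stem count as zero. Let $O_\beta$ be the set of $Z$-checksums of subsets of $J_\sigma$, so $|O_\beta|\le2^\kappa$. For fixed $Z$, choose the vectors greedily so that the sets
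$$y(\beta,\pi,Z)+O_\beta\tag{5}$$
are pairwise disjoint. There are at most $\Gamma2^K\lambda P$ pairs $(\beta,\pi)$, and each earlier pair excludes at most $4^\kappa$ values. So the choice is possible.

Apply Lemma 8 to each $(\beta,\pi)$. Each word $z$ gives a *lifted block* $J_\sigma\cup\{(x,z_x):x\in b\}$. Lifted blocks have two properties.

- **(L1)** Each main cluster lies in lifted blocks of exactly one base block $\beta$, and in exactly one of them for each $\pi$.
- **(L2)** Any other subset of a lifted block with at least $j'$ elements has level greater than $j$. It lies in only one lifted block, over all $\beta$ and $\pi$.

For (L1), a lifted block containing the cluster (4) must have the same core. The checksum of the cluster then selects $\beta$, and Lemma 8 gives exactly one word for each $\pi$.

For (L2), let $W$ be such a subset, and let $Z$ be its support. Fact 6, applied with small groups in place of vertices, shows that $|Z|>j$ and that $W$ has more than $r$ elements outside $J_\sigma$. Its $Z$-checksum lies in (5), and therefore determines $(\beta,\pi)$. Lemma 8 then determines the word.

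**Step 3: Tiles.** For each $\beta=(\sigma,b)$, apply Lemma 10 at the small scale, with $j'$ in place of $j$. The classes are the single elements of $J_\sigma$ and the large groups in $b$. The family $\mathcal G$ consists of the main clusters of $\beta$, and $\mathcal B_\pi$ consists of the lifted blocks of $(\beta,\pi)$.

The small-scale support of every covered edge has at least $j'$ elements and lies in a lifted block. By (L1) and (L2), it determines $\beta$. So the tiles for all $\beta$ together form a packing, which covers $h_W$ for every main cluster $W$.

**Step 4: Completion.** Mark every set $Z$ with $j<|Z|\le\kappa$ that lies in a valid cell. By validity, none of these sets was marked before.

Assign each cluster with such a support $Z$ to one cell. If it has at least $j'$ elements and lies in a lifted block, assign it to the cell of that block, which is unique by (L2). Otherwise assign it to the first valid cell containing $Z$. Assign each main cluster to the cell of its base block.

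For a valid cell $C$, take the union of $h_W$ over its assigned clusters. This union contains all edges of the tiles made for $C$ in Step 3. Let $L_C$ be what remains after removing those edges. By Fact 5, $L_C$ is divisible. At the large scale its edges have level greater than $j$, because the main clusters are fully covered.

Apply Lemma 12 to $L_C$ at the large scale. It gives a family $\mathcal G_C$ of sets of size greater than $j$ and a decomposition of $L_C\cup H_{\mathcal G_C}$. Since $L_C$ lies in $K$ large groups and the stem, there are only $O(1)$ possibilities for it up to relabeling. Hence some $\rho=O(1)$ new groups always suffice.

Use Lemma 15 to append $\rho$ points to every valid cell, and take the corresponding large groups as the new groups. Each member of $\mathcal G_C$ contains an appended point. It therefore lies in no earlier frame and in no other extended cell, and it is not yet marked. Mark these sets and add the decompositions. The extended cells are the frames of this stage.

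The stage has covered, exactly once, the sets $h_W$ for main $W$ and the sets $H_Z$ for newly marked $Z$. None of these edges was covered earlier, since earlier shapes have level at most $j$. Clusters of the current shape with marked support were already covered. So the invariant is preserved.

### C. Proof of Theorem 4

After the last stage every shape has been treated, so the tiles decompose $H(V)$. The constants in Section IV-A do not depend on any stage. The constants $\Lambda$ and $\rho$ and the bounds on the offsets are chosen stage by stage, and $M$ is taken large last.

We show by induction on the stages that the following are fast:

1. deciding whether a cell is valid;
2. computing its extension;
3. listing the tiles and marked sets that it creates.

Whether a set was marked in an earlier stage is decided by listing the $O(1)$ frames that contain it, using (F1). This gives item 1, and Lemma 15 gives item 2.

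For item 3, the weights, labels, check values and assigned clusters of a cell depend only on $O(1)$ valid cells and on the colors of their subsets. These cells are found by applying (F1) a bounded number of times, and the colors are fast by Lemma 13. Lemmas 8, 10 and 12 are applied only to objects of bounded size. There are $O(1)$ stages, so the total time remains $2^{O(\log^*N)}\log N$.

Finally, let $e$ be an edge with large-scale support $U$. Its tile was created at a stage of level at most $|U|$, by a frame containing $U$. We list these $O(1)$ frames and their tiles, and output the tile containing $e$. ∎

## V. Large Sets and Nested Steiner Systems

In this section, we deduce the remaining results from Theorem 4. As in [13], labels are represented by auxiliary vertices.

### A. Proof of Theorem 1

Put $w=(k!)^2$. Admissibility depends only on $n$ modulo $w$, since $\binom{a+w}{i}\equiv\binom ai\pmod{k!}$ for $i\le k$. It therefore suffices to treat $n=n_0+Mw$ for each of finitely many admissible $n_0\ge2k$.

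By admissibility,
$$c_i=\prod_{t_i\le h<t_{i+1}}\frac{n-h}{k-h}$$
is an integer. A divisor of a product is a product of divisors of the factors. So there are positive integers $b_h\mid n_0-h$ such that, for every $i$,
$$\prod_{t_i\le h<t_{i+1}}b_h=\prod_{t_i\le h<t_{i+1}}(k-h).$$
Each $b_h$ divides $w$.

Let $V$ consist of $n$ *points* and, for each $t_1\le h<t_\ell$, of $(n-h)/b_h$ vertices of sort $h$. Its type is $\mathbf v+M\mathbf a$, where $\mathbf a$ has entry $w$ for points and $w/b_h$ for sort $h$. A value of $z_i$ is a choice of one vertex of each sort $h$ with $t_i\le h<t_{i+1}$. There are exactly $c_i$ such choices.

A tile consists of $k$ points and a full label $(z_1,\dots,z_{\ell-1})$. An edge of the $i$-th type consists of $t_i$ points and values of $z_i,\dots,z_{\ell-1}$. All edges have size $\kappa=t_\ell$, and tiles have size $f=k+t_\ell-t_1>\kappa$. A decomposition of $H(V)$ is exactly a nested system, and the query in Theorem 1 asks for the tile containing a given edge. It remains to check the two hypotheses of Theorem 4.

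For the $i$-th edge type, the product in the first hypothesis is
$$\frac{w^{k-t_i}}{(k-t_i)!}\prod_{t_1\le h<t_i}\frac{w}{b_h}=\frac{w^{k-t_1}}{(k-t_1)!},$$
which does not depend on $i$.

For the second hypothesis, let $M\ge0$ be arbitrary, and let $D_i$ be an integral $S(t_i,k,n)$. It exists by Fact 7(b), and trivially if $t_i\in\{0,k\}$. Start with $D(\,)=D_\ell$ and define, for decreasing $i$,
$$D(z_i,\dots,z_{\ell-1})=
\begin{cases}
D(z_{i+1},\dots,z_{\ell-1})-(c_i-1)D_i&\text{for one fixed value of }z_i,\\
D_i&\text{for all other values.}
\end{cases}$$
By double counting, an integral $S(t_{i+1},k,n)$ covers each $t_i$-set with weight $c_i$. So each $D(z_i,\dots,z_{\ell-1})$ is an integral $S(t_i,k,n)$, and their sum over $z_i$ is $D(z_{i+1},\dots,z_{\ell-1})$.

Give the tile with point set $Q$ and label $z$ the coefficient of $Q$ in $D(z)$. The edge $(T,z_i,\dots,z_{\ell-1})$ then receives the weight with which $D(z_i,\dots,z_{\ell-1})$ covers $T$, which is one. Hence $H(V)$ is divisible, and Theorem 4 applies. ∎

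### B. Proofs of the Corollaries

For Corollary 2, use the chain $(t,k)$. The system $S(k,k,n)$ consists of all $k$-sets, and $z_1$ is the class. The queries with $i=2$ and $i=1$ are the two required computations.

For Corollary 3, use the chain $(0,t)$. An $S(0,k,n)$ is a single block, so $z_1$ numbers the blocks of the $S(t,k,n)$ bijectively. The query with $i=1$ is the encoder. Two blocks share at most $t-1$ points, which gives the distance.

After at most $k-t$ errors, the received support has at most $2k$ points and retains at least $t$ points of the transmitted block. The decoder queries each of its $t$-subsets, and outputs the label of the unique block within distance $k-t$. ∎

## VI. Conclusion

For all fixed parameters and all sufficiently large admissible orders, we constructed large sets of Steiner systems, resolvable systems and complete resolutions, with every block and label computable in nearly logarithmic time. The argument also gives a proof of their existence that is free of probability. We have not estimated the threshold on $n$, and the constants are far too large to produce small examples. It remains open to obtain a comparable construction when $k$ grows with $n$, with running time polynomial in $k$ and $\log n$.
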